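\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Hyp}[Thm]{Hypothesis}
\newtheorem{Ex}[Thm]{Examples}
\newtheorem{Con}[Thm]{Convention}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\qedsymbol}{\textbf{q.e.d.}}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\oQ}{\overline{\mathbb{Q}}}
\newcommand{\oX}{\overline{X}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
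\newcommand{\FX}{\mathfrak{X}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\half}{\tfrac12}
\newcommand{\adeg}{\mathop{\widehat{\mathrm{deg}}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Boundary cycles and central $L$-values\\ on exceptional Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study algebraic cycles coming from the boundary motive of Shimura varieties
of $\BQ$-rank one and of type $D_4$ (triality included) or $E_6$. They are
governed by twisted triple product and exterior cube $L$-functions. We prove
that the normalized central value is an algebraic number, and that it vanishes
exactly when the cycle is homologically trivial. In that case we prove a formula
of Gross--Zagier type: modulo logarithms of algebraic numbers, the archimedean
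height pairing of the cycle with a second boundary cycle is the normalized
central derivative.
\end{abstract}

\noindent{\footnotesize Math.\ Subj.\ Class.\ (2020) numbers: 11G18 (11F67, 14C25, 14G40).}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

In this paper, we relate certain extensions arising from the boundary of a
Shimura variety $X$ to central values and derivatives of $L$-functions. The
starting point is Wildeshaus's exact triangle
\[
\partial M_{gm}(X)\longrightarrow M_{gm}(X)\longrightarrow M^c_{gm}(X)
\longrightarrow \partial M_{gm}(X)[1]
\]
\cite{W}. One of its purposes was to turn Harder's constructions in Eisenstein
cohomology \cite{H} into elements of motivic cohomology. Once such an element is
available, one wants to know whether it is zero, and which $L$-value decides.

We take $X$ of $\BQ$-rank one, with a toroidal compactification $\oX$ whose
boundary $Y$ is a smooth family of abelian varieties of dimension $g$. The two
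examples we have in mind are not of abelian type. The first is a sixfold attached
to a trialitarian form of $D_4$, with $g=4$. The second has dimension $16$ and is
attached to a form of $E_6$, with $g=10$. An automorphic representation $\tau$ of
the Levi subgroup has an $L$-function $L(s)$ of degree $2g$. It is a twisted
triple product in the first example, and an exterior cube in the second.

To a tempered $\tau$ in the middle cohomology of $Y$, subject to
Hypothesis~\ref{hyptau}, we attach a cycle $Z$ on $\oX\times Y$, supported on
$Y\times Y$ (Section~\ref{cycles}). Theorem~\ref{value} states that
\[
\pi^g\,\frac{L(1/2)}{L(3/2)}
\]
is an algebraic number, and that it is zero if and only if $Z$ is homologically
trivial. When this happens, Theorem~\ref{derivative} gives
\[
h(Z,Z')\;\equiv\;\pi^g\,\frac{L'(1/2)}{L(3/2)} \pmod{\CL}
\]
for a second boundary cycle $Z'$. Here $h$ is the archimedean height, and $\CL$ is
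the $\oQ$-span of the logarithms of positive algebraic numbers. Thus $Z$ is
non-zero in the Chow group unless the right hand side lies in $\CL$.

This falls short of what the conjecture of Beilinson and Bloch \cite{Be,Bl}
suggests, namely that $L'(1/2)\ne0$ alone forces $Z\ne0$. The missing ingredient
is the computation of the local heights at the places of bad reduction, which we
have not been able to carry out (Remark~\ref{missing}). We also treat constant
coefficients only, so that $\tau$ has one of finitely many weights.

The idea that the constant term of an Eisenstein series should be the height of a
mixed motive is Harder's \cite{H}; see Scholl \cite{S} for the general formalism.
Bajpai and Cavicchi \cite{BC} constructed the relevant extensions of Hodge
structures on Picard surfaces, and proposed to compute their height. For curves,
K\"uhn \cite{Kue} expressed N\'eron--Tate heights of cuspidal divisors through
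scattering constants. The known formulae for central derivatives
\cite{GZ,YZZ,LL}, and the conjectures of \cite{GK,Li}, concern special cycles on
Shimura varieties of abelian type. We know of no earlier result of this kind
outside abelian type, or for the exterior cube. The pole of an Eisenstein series
on $E_6$ was used to study exterior cube central values by Pollack, Wan and Zydor
\cite{PWZ}. The algebraicity statement is of the kind proved for other groups by
Harder and Raghuram \cite{HR}, but the ratio arises here as an intersection number.

The proofs rest on three points. First, the self-intersection formula for
arithmetic cycles on a divisor with linear neighbourhood can be checked on the
normal bundle (Section~\ref{invariance}). This is an analogue of the analytical
invariance of \cite[Thm.~5.1]{W}. Second, the archimedean intertwining operator
acts by one and the same explicit scalar on all the classes under consideration
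(Section~\ref{scattering}). Third, the Eisenstein series of a primitive harmonic
form on $Y$ satisfies a $dd^c$-equation which makes it a Green current
(Section~\ref{central}).

Sections~\ref{invariance} and \ref{scattering} can be read in either order.
Section~\ref{central} needs only the latter, and Section~\ref{height} needs both.

\section{Notations and conventions}\label{notations}

Varieties are defined over $\oQ\subset\BC$. Chow groups have coefficients in
$\oQ$, and cohomology has coefficients in $\BC$ unless others are indicated. We
normalize $d^c$ by $dd^c\log|z|^2=\delta_0$.

Fix a Shimura datum $(G,\FX)$, with $G$ adjoint and absolutely simple of type $D$
or $E$. We assume that $G$ has $\BQ$-rank one, and that a proper parabolic
$\BQ$-subgroup $P=MN$ is the stabilizer of a highest root line. Then $N$ is a
Heisenberg group of dimension $2g+1$, and $P$ acts on its centre by the highest
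root $\theta$. The root groups of $\pm\theta$ generate a $\BQ$-subgroup $H$ of type
$A_1$. Let $w\in H(\BQ)$ be its standard Weyl element. We have
\begin{equation}\label{weyl}
w^2=\theta^\vee(-1),\qquad w\,x\,w^{-1}=x\cdot\theta^\vee(\theta(x))^{-1}
\quad (x\in M).
\end{equation}

For a neat level $K=\prod_pK_p$, let $X=G(\BQ)\backslash\FX\times G(\BA_f)/K$, and
$d=\dim X$. We use the following facts on its toroidal compactification
\cite{AMRT}, \cite[Chap.~6, Thms.~11.18 and 12.4]{P}.

\begin{itemize}
\item[(G1)] $\oX$ is smooth and projective, and the boundary
$i:Y\hookrightarrow\oX$ is a smooth divisor. It is a torsor under an abelian scheme
of relative dimension $g$ over a union $S$ of compact arithmetic quotients of the
symmetric domain of $M$. With $m=\dim S$, we have $d=m+g+1$. As a bundle of real
tori, $Y\to S$ is flat, with holomorphic leaves. Forms on $Y$ thus have a
horizontal and a vertical degree.

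\item[(G2)] $X_P:=P(\BQ)\backslash\FX\times G(\BA_f)/K$ is the punctured unit disc
bundle of the normal bundle $\CN$ of $Y$, for a smooth metric. The map $X_P\to X$
extends to an isomorphism between neighbourhoods of $Y$. Put
\[
t:=-\log\|\cdot\|^2 .
\]
On $\FX\times G(\BA_f)$, this function transforms under $P(\BA)$ by $|\theta|$. It
factors as $t_\infty t_f$, where $t_f$ has rational values, and $t_\infty$ is
$4\pi$ times the height function of the Siegel domain. The curvature $dd^ct$ is
vertical, and equal to minus a polarization.

\item[(G3)] For a suitable integer $n>1$, the element $\theta^\vee(n)$ induces an
\'etale $S$-endomorphism $[n]$ of $Y$ of degree $n^{2g}$, with linear part $n$. It
also induces an isometry $[n]^*\CN\cong\CN^{\otimes n^2}$. Both are defined over
$\oQ$.
\end{itemize}
Forms on $Y$ are pulled back to $X_P$ without change of notation.

\begin{Ex}\label{examples}
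(a)~Let $B$ be a quaternion algebra over a totally real cubic field, with trivial
corestriction to $\BQ$, and split at exactly one real place. The trialitarian group
with anisotropic kernel $SL_1(B)$ \cite{T} has real form $SO(6,2)$, up to isogeny.
Here $(d,g,m)=(6,4,1)$, and $Y\to S$ is, up to isogeny, one of Mumford's families
of abelian fourfolds \cite{Mu}.

(b)~Take an outer form of $E_6$ with real form $E_{6(-14)}$, which is a non-split
inner form at a non-empty finite set of primes, and quasi-split at the other
primes \cite{PR}. The only node distinguished in all the local Tits indices is
the one adjacent to $-\theta$. By Harder's Hasse principle for parabolic subgroups,
the group satisfies our assumptions. Here $(d,g,m)=(16,10,5)$, and the derived
group of $M$ has real form $SU(5,1)$, up to isogeny.
\end{Ex}

\begin{Con}\label{arakelov}
Let $\CL\subset\BC$ be the $\oQ$-span of the numbers $\log|a|$, $a\in\oQ^\times$.
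We use the arithmetic Chow groups of \cite{GS} over the \emph{field} $\oQ$, with
its given embedding, and extend coefficients by linearity. An arithmetic cycle on
a smooth projective variety $W$ is then a pair $(z,\gamma)$, where $z$ has
coefficients in $\oQ$, and $\gamma$ is a complex current whose \emph{curvature}
$dd^c\gamma+\delta_z$ is smooth. In codimension $\dim W+1$, integration of $\gamma$
defines a degree map $\adeg$ with values in $\BC/\CL$.

Let $z$ and $z'$ be homologically trivial, with codimensions adding up to
$\dim W+1$. Choose $\gamma$ with curvature zero, and put
\[
h(z,z'):=\adeg\bigl((z,\gamma)\cdot(z',\gamma')\bigr)\in\BC/\CL .
\]
This depends only on the classes of $z$ and $z'$ in the Chow group. For cycles
with disjoint supports it is represented by $\int_{z'}\gamma$, the archimedean
local height.
\end{Con}

\section{Definition of the boundary cycles}\label{cycles}

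Let $\CP$ be the local system on $S$ of primitive classes in the $g$-th cohomology
of the fibres of $Y\to S$. Then $H^j(S,\CP)$ is a direct summand of $H^{j+g}(Y)$.
We identify each of its classes with the harmonic $\CP$-valued form representing
it. This is a closed form $\alpha$ on $Y$, invariant along the fibres and of
vertical degree $g$. It satisfies
\begin{equation}\label{primitive}
dd^ct\wedge\alpha=0,\qquad [n]^*\alpha=n^g\alpha .
\end{equation}
The space of these forms is stable under decomposition into Hodge types.

Let $\CA$ be the space of automorphic forms on the compact quotient
\[
M(\BQ)\,\theta^\vee(\BR_{>0})\backslash M(\BA).
\]
It is a direct sum of irreducible unitary representations $\tau'$. Write
$I(\tau',s)$ for the normalized induction of $\tau'\otimes|\theta|^s$ from $P$ to
$G$, and use the same notation locally. Let $K_\infty$ be the stabilizer of a point
of $\FX$, and $\Fp$ the complexified tangent space at that point.

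On $X_P$, a form $\alpha$ as above is invariant under $N(\BA)$, and is multiplied by
$\lambda^g$ under $\theta^\vee(\lambda)$, $\lambda>0$. The modulus character of $P$
is $|\theta|^{g+1}$. Hence
\begin{equation}\label{section}
t^{s+1/2}\alpha\ \in\ \Hom_{K_\infty}\bigl(\Lambda^{j+g}\Fp,\,I(\CA,s)^K\bigr).
\end{equation}
By Matsushima's formula, $H^*(S,\CP)$ is the direct sum of the contributions of the
$\tau'$. Each of them is a multiple of the Hecke module $I(\tau'_f,-\half)^K$.

\begin{Hyp}\label{hyptau}
We fix an irreducible $\tau\subset\CA$ such that:
\begin{itemize}
\item[(a)] $\tau$ is trivial on $\theta^\vee(\BA^\times)$;
\item[(b)] every $\tau'\subset\CA$ with $\tau'_p\cong\tau_p$ for almost all $p$ is
tempered at all places, and has the same infinitesimal character as $\tau$;
\item[(c)] $\tau_\infty$ has non-zero cohomology with coefficients in $\CP$.
\end{itemize}
\end{Hyp}

Condition (b) is a form of the Ramanujan conjecture. In Example~\ref{examples}~(a),
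the hypothesis holds for the Hilbert newforms which transfer to $B^\times$ and have
trivial central character and weight $(4,4,4)$ or $(6,2,2)$, up to order. This
follows from strong multiplicity one and \cite{Bla}. The second weight is
unbalanced, and so lies outside the range of \cite{GK}.

For tempered $\tau'$, let $J(\tau'_f)$ be the Langlands quotient of
$I(\tau'_f,\half)$. It is also a submodule of $I(\tau'_f,-\half)$. We take $K$ so
small that $J(\tau_f)^K\ne0$. Fix a finite set $\Sigma$ of primes outside of which
all data are unramified. Let $r$ be the representation of ${}^LM$ on the
abelianization of the Lie algebra dual to $N$. It has dimension $2g$. Put
\[
L(s):=\prod_{p\notin\Sigma}L(s,\tau_p,r).
\]
By (b), this product converges absolutely for $\mathrm{Re}\,s>1$, so that
$L(3/2)\neq0$. It has a meromorphic continuation \cite{La}. By (a), it does not
change when $r$ is replaced by its dual.

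Define $A\subset H^*(S,\CP)$ as the sum of the contributions of the $\tau'$ with
$\tau'_p\cong\tau_p$ for all $p\notin\Sigma$. By (c), it is non-zero. Tempered
cohomological representations of $M(\BR)$ are in the discrete series, and have
cohomology in degree $m$ only \cite[III.5.1]{BW}. Therefore
\[
A\subset H^m(S,\CP)\subset H^{d-1}(Y).
\]
Poincar\'e duality identifies the dual of $A$ with its complex conjugate
$\overline A$. Fix a basis $(\alpha_j)$ of $A$ consisting of forms of pure type,
and let $(\alpha_j^\vee)$ be the dual basis of $\overline A$.

Let $\CH$ be the Hecke algebra of $(G(\BA_f),K)$ over $\oQ$. Hecke correspondences
extend to finite correspondences of $\oX$. Their restrictions to $Y$, weighted by
the ramification indices, induce the action of $\CH$ on $H^*(S,\CP)$. We let
correspondences act from the second factor to the first. On $Y\times Y$, the symbols
$[n]$, $\CN$ and $t$ refer to the first factor.

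\begin{Prop}\label{projector}
There are classes $e$ and $e_\varphi$, for $\varphi\in\CH$, in $CH^{d-1}(Y\times Y)$,
on which $[n]^*$ acts by $n^g$, and whose cohomology classes are
\[
\varepsilon=\sum_j\alpha_j\boxtimes\alpha_j^\vee,\qquad
\varepsilon_\varphi=\sum_j\alpha_j^\vee\boxtimes\varphi\alpha_j .
\]
\end{Prop}

\begin{proof}
The map $y\mapsto[n]y-y$ is finite \'etale from $Y$ onto the associated abelian
scheme. It is an isomorphism on cohomology, and transforms $[n]$ into multiplication
by $n$. Pulling back the projectors of \cite{DM,Ku}, we get a correspondence $\Pi$
of $Y$ which projects onto $H^*(S,\CP)$, and satisfies $[n]^*\circ\Pi=n^g\Pi$.

Suppose that $\tau'$ contributes to $H^*(S,\CP)$ with the same Hecke eigenvalues
outside $\Sigma$ as $\tau$. Let $\nu$ be the real part of the exponent of $\tau'_p$,
for $p\notin\Sigma$. It is orthogonal to $\theta$, and $\nu-\theta/2$ is Weyl
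conjugate to $-\theta/2$. Comparing lengths gives $\nu=0$. The Weyl element which
conjugates the two Satake parameters then fixes $\theta$, so lies in the Weyl group
of $M$. Hence $\tau'_p\cong\tau_p$.

The spherical Hecke algebra acts semisimply on $H^*(S,\CP)$, and preserves rational
cohomology. So some $T\in\CH$ projects onto $A$. Up to sign, take $e=\Pi\circ T$ and
$e_\varphi=\Pi\circ{}^t(\varphi\circ e)$.
\end{proof}

In particular, $A$ is defined over $\oQ$.

\begin{Def}
The \emph{boundary cycles} attached to $\tau$ are
\[
Z:=(i\times\mathrm{id})_*e,\qquad Z_\varphi:=(i\times\mathrm{id})_*e_\varphi
\qquad\text{in } CH^d(\oX\times Y).
\]
\end{Def}

Note that $\oX\times Y$ has dimension $2d-1$. The cycle $Z$ is homologically trivial
if and only if $i_*$ vanishes on $A$. In that case $i_*$ vanishes on $\overline A$,
and all the $Z_\varphi$ are homologically trivial as well.

\begin{Rem}
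By \cite[Sect.~8]{W}, the boundary motive of $X$ is the motive of the punctured
normal bundle of $Y$. Since $c_1(\CN)$ kills $\CP$, its cohomology contains two
copies of $A$, in degrees $d-1$ and $d$. The cycle $Z$ is the obstruction to lifting
the second copy to $X$ motivically. More precisely, by localization, $Z=0$ if and
only if $e$ is the residue of an element of $CH^d(X\times Y,1)$.
\end{Rem}

\section{Analytical invariance of heights}\label{invariance}

Let $i:D\hookrightarrow W$ be a smooth divisor in a smooth projective variety, with
a hermitian metric on its normal bundle $\CN$. Assume given a biholomorphic map
between neighbourhoods of $D$ in $W$ and in $\CN$, which induces the identity on $D$
and on $\CN$. We use it to define $t=-\log\|\cdot\|^2$ near $D$, and to extend forms
from $D$ to a neighbourhood. Let $\chi$ be a smooth function of $t$, supported in
this neighbourhood and equal to $1$ near $D$.

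For an arithmetic cycle $\hat e=(e,\gamma)$ on $D$ with curvature $\varepsilon$, put
\[
\iota(\hat e):=(i_*e,\ i_*\gamma+\chi\,t\,\varepsilon).
\]
By the Poincar\'e--Lelong formula this is an arithmetic cycle on $W$. Near $D$, its
curvature is $dd^ct\wedge\varepsilon$.

\begin{Thm}[Self-intersection]\label{self}
We have $i^*\iota(\hat e)=\hat c_1(\CN)\cdot\hat e$.
\end{Thm}

The left hand side does not depend on $\chi$. We need the fact that restriction of
arithmetic cycles is local in the analytic topology.

\begin{Lemma}\label{local}
Let $F$ be a smooth divisor in a smooth projective variety $V$, and $(z,\gamma)$ an
arithmetic cycle on $V$. Assume that near $F$, it is the pull-back of an arithmetic
cycle $(z_0,\gamma_0)$ on $F$ under a holomorphic retraction, defined near the
support of $(z_0,\gamma_0)$. Then its restriction to $F$ is $(z_0,\gamma_0)$.
\end{Lemma}

\begin{proof}
Write $\gamma_0=\gamma_0'+\partial u+\bar\partial v$, with $\gamma_0'$ of logarithmic
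type \cite[1.3]{GS}. Using Green's operators, we may take $u$ and $v$ smooth outside
the support of $(z_0,\gamma_0)$. After multiplying them by a cut-off function, we
may then assume that $u$, $v$ and $\gamma_0'$ are supported in a small neighbourhood
of that support. Pull back $u$ and $v$ by the retraction, and cut them off away from
$F$. This replaces $\gamma$ by an equivalent current which, near $F$, is the
pull-back of $\gamma'_0$. It is of logarithmic type there, so it computes the
restriction, and it restricts to $\gamma_0'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{self}]
First let $W=\BP(\CN\oplus\CO)$, with projection $q$ to $D$. By the definition of the
$*$-product, $\iota(\hat e)=(D,\chi t)\cdot q^*\hat e$. The formula follows by
restriction to $D$.

In general, let $V$ be the blow-up of $W\times\BP^1$ along $D\times\{\infty\}$. The
strict transform of $D\times\BP^1$ has normal bundle $\CN\boxtimes\CO(-\infty)$, and
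again has a linear neighbourhood. Metrize $\CO(-\infty)$ so that its standard
generators near $0$ and near $\infty$ have norm one. Consider the class
\[
\iota(\mathrm{pr}^*\hat e)\big|_{D\times\BP^1}
-\hat c_1\bigl(\CN\boxtimes\CO(-\infty)\bigr)\cdot\mathrm{pr}^*\hat e .
\]
Its curvature is zero, and so is its image in the Chow group, by the usual
self-intersection formula. It is therefore of the form $(0,\eta)$, with $\eta$
closed. Hence its restrictions to $D\times\{0\}$ and $D\times\{\infty\}$ agree.

Apply Lemma~\ref{local} to the divisors $W\times\{0\}$ and $\BP(\CN\oplus\CO)$ of
$V$. It shows that these two restrictions are the differences of the two sides of the
theorem, for $W$ and for $\BP(\CN\oplus\CO)$ respectively. The second is zero.
\end{proof}

By (G2), this applies to $W=\oX\times Y$ and $D=Y\times Y$. Lift the classes of
Proposition~\ref{projector} to arithmetic cycles $\hat e$ and $\hat e_\varphi$ with
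curvatures $\varepsilon$ and $\varepsilon_\varphi$.

\begin{Cor}\label{localterm}
We have $\adeg\bigl(\iota(\hat e)|_{Y\times Y}\cdot\hat e_\varphi\bigr)=0$ in
$\BC/\CL$.
\end{Cor}

\begin{proof}
By Theorem~\ref{self}, the number in question is
$b=\adeg(\hat c_1(\CN)\cdot\hat e\cdot\hat e_\varphi)$. By \eqref{primitive}, the form
$dd^ct$ kills $\varepsilon$ and $\varepsilon_\varphi$. So $b$ does not depend on the
choice of lifts with these curvatures. Now $[n]^*\hat e$ lifts $n^ge$ and has
curvature $n^g\varepsilon$, and likewise for $\hat e_\varphi$. Pulling back the
product by $[n]$ and using (G3), we get $n^{2g+2}b=n^{2g}b$.
\end{proof}

\section{The scattering operator}\label{scattering}

Let $\tau'$ contribute to $A$. It is trivial on $\theta^\vee(\BA^\times)$. By
\eqref{weyl}, conjugation by $w$ then fixes each function in $\tau'$, and each local
component of $\tau'$. The standard intertwining integral attached to $w$ thus defines
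\[
\mathbf M(s)=\bigotimes_v\mathbf M_v(s):I(\tau',s)\longrightarrow I(\tau',-s).
\]
The measure on $N(\BA)$ is the Tamagawa measure, factored by means of a rational gauge
form. Since $\tau'$ is tempered, the local integrals converge for
$\mathrm{Re}\,s>0$.

\begin{Thm}[Scattering]\label{Phi}
(a)~There is a meromorphic function $\Phi(s)$ with values in $\mathrm{End}(A)$ such
that
\[
\mathbf M(s)\bigl(t^{1/2+s}\alpha\bigr)=t^{1/2-s}\,\Phi(s)\alpha\qquad(\alpha\in A).
\]
(b)~The function $(s-\half)\,\Phi(s)/L(s)$ is holomorphic at $s=\half$.

\noindent
(c)~There is an element $\varphi\in\CH$ such that
\[
\tr\bigl(\varphi\,\Phi(s)\bigr)=\frac{u(s)}{s-\half}\cdot\pi^g\,\frac{L(s)}{L(1+s)},
\]
with $u$ holomorphic at $\half$, and $u(\half)=1$.
\end{Thm}

The main point is archimedean. Choose the base point of $\FX$ so that its Cartan
involution is defined over $\oQ$, stabilizes $H$, and induces $\mathrm{Ad}(w)$ on $H$.
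Then $w\in K_\infty$, and $t_\infty$ takes a value in $\pi\oQ^\times$ at that point.
The Cartan involution is inner. It equals $\mathrm{Ad}(wC)$, for an element $C$ of
$M(\BR)\cap K_\infty$ centralizing $H$.

We restrict to the identity component $G(\BR)^+$. The restriction of $\tau'_\infty$ to
$M(\BR)\cap G(\BR)^+$ is a finite sum of discrete series. Let $\sigma$ run through
those which contribute to $A$. We identify the modules $I(\sigma,s)$ with each other,
as $K_\infty$-modules, through multiplication by powers of $t_\infty$.

\begin{Prop}\label{arch}
The operator $\mathbf M_\infty(s)$ acts on
$\Hom_{K_\infty}(\Lambda^{d-1}\Fp,I(\sigma,s))$ by a scalar $c(\sigma,s)$. The number
$c(\sigma,\half)$ lies in $\pi^{g+2}\,\oQ^\times$, and does not depend on $\sigma$.
\end{Prop}

\begin{proof}
\emph{Step 1: the infinitesimal character.} A non-zero $\alpha\in A$ belonging to
$\sigma$ is not exact on $X_P$. Indeed, the kernel of $H^{d-1}(Y)\to H^{d-1}(X_P)$
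consists of the multiples of $c_1(\CN)$, and these meet $H^m(S,\CP)$ trivially. So
$I(\sigma,-\half)$ has non-zero $(\Fg,K_\infty)$-cohomology. By Wigner's lemma, its
infinitesimal character $\rho'$ is the half sum of a system $\Delta'$ of positive
roots. As $\langle\rho',\theta^\vee\rangle=-1$, the root $-\theta$ is simple in
$\Delta'$. The infinitesimal character of $I(\sigma,s)$ is $\rho'+(s+\half)\theta$.

\emph{Step 2: the other constituents.} Let $J$ be the Langlands quotient of
$I(\sigma,\half)$. Any other constituent has a Langlands exponent $\nu$ with
$|\nu|<|\theta|/2$ \cite[IV.4.13]{BW}. On a suitable Cartan subalgebra,
$2\nu=\rho''-\vartheta\rho''$, where $\rho''$ is a half sum of positive roots and
$\vartheta$ is the Cartan involution. The latter acts through the Weyl group, so
$2\nu$ lies in the root lattice. The roots are the shortest non-zero vectors of that
lattice. Hence $\nu=0$, and since $\rho''$ is regular, the constituent is in the
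discrete series. Its cochains are then concentrated in degree $d$ \cite[II.5.3]{BW}.
Therefore
\begin{equation}\label{cochains}
\Hom_{K_\infty}\bigl(\Lambda^{d-1}\Fp,I(\sigma,\half)\bigr)
=\Hom_{K_\infty}(\Lambda^{d-1}\Fp,J).
\end{equation}

\emph{Step 3: $J$ is unitary.} By \cite[III.3.3]{BW}, the module $I(\sigma,\half)$ has
no cohomology below degree $d$, while $I(\sigma,-\half)$ does. They are not isomorphic,
so they are reducible. By \cite[Thm.~1.1]{SV}, reducibility of $I(\sigma,s)$ requires
one of the following:
\begin{itemize}
\item[(i)] some root $\gamma\neq\pm\theta$ is integral for $\rho'+(s+\half)\theta$, and
its sign is changed by the reflection $s_\theta$;
\item[(ii)] $2s$ is an integer of a parity determined by $\sigma$.
\end{itemize}
For $0\le s<\half$, the only integral roots other than $\pm\theta$ are those of $M$.
At $s=\half$, the root $\theta$ is simple. So (i) fails on $[0,\half]$, and the parity
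in (ii) is odd. Hence $I(\sigma,s)$ is irreducible for $0\le s<\half$. These modules
form a complementary series, and its end point $J$ is unitary \cite[Chap.~XVI]{Kn}.

\emph{Step 4: the scalar.} By Step 3, \eqref{cochains} and \cite{VZ}, the module $J$
is some $A_{\mathfrak q}(0)$. The only $K_\infty$-type it shares with $\Lambda^*\Fp$
is its lowest one. The lowest $K_\infty$-types of $I(\sigma,s)$ have multiplicity one,
and occur in the Langlands quotient whenever $\mathrm{Re}\,s>0$ \cite[Chap.~XV]{Kn}.
So $\mathbf M_\infty(s)$ acts on our space by a scalar $c(\sigma,s)$, which is
holomorphic and non-zero for $\mathrm{Re}\,s>0$.

Let $\pm k_1,\dots,\pm k_g$, with $k_j>0$, be the values of $\rho'+\theta/2$ on the
coroots of $N$ other than $\theta^\vee$. They lie in $\half+\BZ$. By
Hypothesis~\ref{hyptau}~(b), they do not depend on $\sigma$. Up to a root of unity,
Langlands's normalizing factor is
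\[
r_\infty(s)=\frac{\sqrt\pi\,\Gamma(s)}{\Gamma(s+\half)}\prod_{j=1}^g\frac{2\pi}{s+k_j}.
\]
By \cite[Thm.~2.1 and Sect.~3]{A}, we have
\[
c(\sigma,s)=a\,t_0^{2s}\,r_\infty(s)\,\kappa_\sigma(s),
\]
with $\kappa_\sigma$ a rational function of modulus one on the imaginary axis. Here
$t_0\in\pi\oQ^\times$ is the value of $t_\infty$ at the base point, and the positive
algebraic number $a$ compares our measure with that of \cite{A}. The function
$\kappa_\sigma$ has no zero or pole in the right half plane. By reflection it has none
at all, so it is constant. As $r_\infty(\half)\in\pi^{g+1}\BQ^\times$, it remains to
show that $\kappa_\sigma$ is a root of unity independent of $\sigma$.

\emph{Step 5: the phase.} Write $\mathbf M_\infty(s)$ as an integral over the opposite
unipotent radical. As $s\to+\infty$, it concentrates at the identity. Hence, if $f$ is
the cochain of $\alpha$, and $v\in\Lambda^{d-1}\Fp$ is an eigenvector of $w^{-1}$ with
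$f(v)(1)\ne0$, then $\kappa_\sigma$ is the eigenvalue.

Let $\lambda$ be the highest weight of the constituent of $\CP$ against which $\sigma$
has cohomology. By \cite[II.5.3]{BW}, we may take for $v$ the product of a horizontal
$m$-vector and of an extremal weight vector in the dual of that constituent. The element
$wC$ acts on $v$ by $(-1)^{d-1}$, and $C$ acts on the horizontal factor by $(-1)^m$. Up
to a fixed sign, $\kappa_\sigma$ is thus the value of an extremal weight on $C$. It is a
root of unity, as $w^4=1$. The roots of $M$ take the values $\pm1$ on $C$. So it suffices
to prove that $\langle\lambda,\beta^\vee\rangle$ is even for each root $\beta$ of $M$:
all extremal weights then have the same value on $C$.

Up to duality and Weyl conjugacy, and on the derived group of $M$, the weight $\lambda$
is the half sum of the roots in $\Delta'$ which are not roots of $M$. The reflection
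$s_\theta$ permutes $\Delta'\setminus\{-\theta\}$. Hence
\[
\langle\lambda,\beta^\vee\rangle
=\sum_{\gamma\in\Delta',\ \langle\gamma,\theta^\vee\rangle=1}
\langle\gamma,\beta^\vee\rangle .
\]
This sum contains exactly one member of each pair $\{\gamma,\theta-\gamma\}$, and the
two members have opposite pairings with $\beta^\vee$. Modulo $2$, it is therefore the
number of roots $\gamma$ with
$\langle\gamma,\theta^\vee\rangle=\langle\gamma,\beta^\vee\rangle=1$. That number is
even, because $\gamma\mapsto\theta+\beta-\gamma$ is an involution of this set without
fixed points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Phi}]
The space $A$ is a direct sum of spaces $I(\tau'_f,-\half)^K$, each belonging to some
$\tau'$ and some $\sigma$. By Proposition~\ref{arch} and the formula of Gindikin and
Karpelevich \cite{La}, part (a) holds, and on such a summand
\[
\Phi(s)=c(\sigma,s)\cdot
\frac{L(s)\,\zeta^\Sigma(2s)}{L(1+s)\,\zeta^\Sigma(1+2s)}\cdot\Psi_{\tau'}(s).
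\]
Here $\zeta^\Sigma$ is the Riemann zeta function without its factors in $\Sigma$, and
\[
\Psi_{\tau'}(s)=t_f^{\,s-1/2}\circ\bigotimes_{p\in\Sigma}\mathbf M_p(s)\circ t_f^{\,s+1/2}
\]
is holomorphic at $\half$. This proves (b).

The image of $\Psi_{\tau'}(\half)$ is $J(\tau'_f)^K$. Since $w^2$ acts trivially on
$\tau'$, the operator $\Psi_{\tau'}(\half)$ is self-adjoint for the scalar product
transported from $I(\tau'_f,0)$ by $t_f^{1/2}$. So it is bijective on its image. It is
also defined over $\oQ$. Indeed, $\tau'_f$ is defined over $\oQ$, being cohomological, and
the matrix coefficients of $\mathbf M_p(s)$ are rational functions of $p^{-s}$
\cite[IV.1.1]{Wa} whose expansions have algebraic coefficients.

The non-zero $\CH$-modules $J(\tau'_f)^K$ are simple, and they determine $\tau'_f$. We
can thus find $\varphi\in\CH$ which kills those with $\tau'_f\not\cong\tau_f$, and
satisfies $\tr(\varphi\,\Psi_\tau(\half))=1$. By Proposition~\ref{arch}, the summands with
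$\tau_f'\cong\tau_f$ then all give the same contribution to the trace. Finally, the
residue of $\zeta^\Sigma(2s)/\zeta^\Sigma(1+2s)$ at $\half$ lies in
$\pi^{-2}\BQ^\times$. We get (c) after multiplying $\varphi$ by an algebraic number.
\end{proof}

From now on, $\varphi$ is as in Theorem~\ref{Phi}~(c).

\section{The central value}\label{central}

\begin{Thm}[Central value]\label{value}
(a)~The function $L(s)$ is holomorphic at $\half$, and
\[
\pi^g\,\frac{L(1/2)}{L(3/2)}\in\oQ .
\]
(b)~We have $L(1/2)=0$ if and only if $Z$ is homologically trivial.
\end{Thm}

For $\alpha\in A$, consider the Eisenstein series
\[
E_s(\alpha):=\sum_{\gamma\in P(\BQ)\backslash G(\BQ)}\gamma^*\bigl(t^{1/2+s}\alpha\bigr).
\]
It is a $(d-1)$-form on $X$. By \eqref{section}, Langlands's theory applies
\cite[I.2, II.1, IV.1, IV.3]{MW}. The series has a meromorphic continuation, with at most
a simple pole at $\half$. By Theorem~\ref{Phi}, its constant term is
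\[
t^{1/2+s}\alpha+t^{1/2-s}\Phi(s)\alpha .
\]
Its Laurent coefficients and their derivatives are orthogonal to cusp forms, so they
vanish when their constant terms do. They differ from their constant terms by forms
which, together with all their invariant derivatives, are $O(t^{-k})$ for every $k$.

We call such forms \emph{negligible}, and write $\approx$ for equality near $Y$ up to a
negligible form. Smooth forms on $\oX$ grow at most polynomially in $t$ for the invariant
metric. So a negligible form defines a current on $\oX$, and this commutes with $d$ and
$d^c$. We denote associated currents by square brackets.

Expand at $s=\half$:
\[
\Phi(s)=\frac{\Phi_{-1}}{s-\half}+\Phi_0+\dots,\qquad
E_s(\alpha)=\frac{R(\alpha)}{s-\half}+E(\alpha)+\dots
\]
Then
\begin{equation}\label{asymptotics}
R(\alpha)\approx\Phi_{-1}\alpha,\qquad
E(\alpha)\approx t\alpha-\log t\cdot\Phi_{-1}\alpha+\Phi_0\alpha .
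\end{equation}
The form $dR(\alpha)$ has constant term zero, so it vanishes. Thus $[R(\alpha)]$ is a
closed current on $\oX$. Put
\[
\ell:=\frac{c_1(K_{\oX}+Y)}{g+2}\in H^2(\oX,\BQ).
\]

\begin{Prop}\label{green}
(a)~In $H^{d+1}(\oX)$ we have $i_*\alpha=\ell\cup[R(\alpha)]$.

\noindent
(b)~If $\Phi_{-1}=0$, then $dd^c[E(\alpha)]=-\delta_Y\wedge\alpha$.
\end{Prop}

\begin{proof}
Let $(g+2)\,\omega$ be the Chern form of $K_X$ for the invariant metric. On $X_P$, the
residue identifies $K_X$ with the pull-back of $K_Y$, which comes from $S$. The invariant
metric is $t^{g+2}$ times a metric coming from $S$. Hence
\[
\omega=\omega_S-dd^c\log t=\omega_S-\frac{dd^ct}{t}+\frac{dt\wedge d^ct}{t^2},
\]
with $\omega_S$ an invariant form on $S$. The form $\omega_S\wedge\alpha$ is a harmonic
$\CP$-valued form of degree $m+2$, and it lies in $A$. So it is zero. Using
\eqref{primitive}, we obtain
\[
dd^c\bigl(t^{1/2+s}\alpha\bigr)=(s^2-\tfrac14)\,t^{s-3/2}\,dt\wedge d^ct\wedge\alpha
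=(s^2-\tfrac14)\,\omega\wedge t^{1/2+s}\alpha .
\]
Since $\omega$ is invariant, it follows that
\[
dd^cE_s(\alpha)=(s^2-\tfrac14)\,\omega\wedge E_s(\alpha).
\]
In particular, $dd^cE(\alpha)=\omega\wedge R(\alpha)$ on $X$.

Now pass to currents, using \eqref{asymptotics}. The term $t\alpha$ contributes
$-\delta_Y\wedge\alpha$. The product of $\log t$ with a smooth form contributes nothing
along $Y$, because the boundary integrals over $\{t=b\}$ are $O(1/b)$. Therefore
\[
dd^c[E(\alpha)]=[\omega\wedge R(\alpha)]-\delta_Y\wedge\alpha .
\]
If $\Phi_{-1}=0$, then $R(\alpha)=0$, and we get (b). For (a), let $\chi$ be a cut-off
function as in Section~\ref{invariance}. The form $\omega+dd^c(\chi\log t)$ is smooth on
$\oX$ and represents $\ell$. By the estimate just used,
$[dd^c(\chi\log t)\wedge R(\alpha)]$ is exact.
\end{proof}

We shall test currents against the following forms. Fix a smooth function $f$ on $\BR$,
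with $f=0$ on $(-\infty,0]$ and $f'=1$ on $[1,\infty)$. For $\beta\in\overline A$ and
large $b$, put
\[
\Theta_b(\beta):=dd^c\bigl(f(t-b)\,\beta\bigr)=f''(t-b)\,dt\wedge d^ct\wedge\beta .
\]
This form has compact support in $X$, and is $\partial$- and $\bar\partial$-closed. By
the Poincar\'e--Lelong formula, it represents $i_*\beta$. If $\psi$ is the sum of a
negligible form and of a form $\psi_0$ which is smooth along $Y$, then
\begin{equation}\label{test}
\lim_{b\to\infty}\int_X\psi\wedge\Theta_b(\beta)=\int_Y\psi_0\wedge\beta .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{value}]
Since $\Phi(s)$ has at most a simple pole, Theorem~\ref{Phi}~(c) shows that $L(s)$ is
holomorphic at $\half$, and that
\begin{equation}\label{residue}
\tr(\varphi\,\Phi_{-1})=\pi^g\,\frac{L(1/2)}{L(3/2)} .
\end{equation}
By \eqref{asymptotics} and \eqref{test}, for $\alpha\in A$ and $\beta\in\overline A$ we
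have
\begin{equation}\label{intersection}
\int_Y\Phi_{-1}\alpha\wedge\beta=\int_{\oX}[R(\alpha)]\cup i_*\beta .
\end{equation}

Suppose that $\alpha$ and $\beta$ lie in $H^{d-1}(Y,\oQ)$. By
Proposition~\ref{green}~(a), the linear equation $\ell\cup x=i_*\alpha$ has a complex
solution. So it has a solution $x\in H^{d-1}(\oX,\oQ)$. By the complex conjugate of the
same statement, $i_*\beta$ is a multiple of $\ell$. The right hand side of
\eqref{intersection} therefore equals $\int x\cup i_*\beta$, which is algebraic. Thus
$\Phi_{-1}$ is defined over $\oQ$, and (a) follows from \eqref{residue}.

If $L(1/2)=0$, then $\Phi_{-1}=0$ by Theorem~\ref{Phi}~(b), and $i_*$ vanishes on $A$ by
Proposition~\ref{green}~(b). Conversely, if $i_*$ vanishes on $A$, then it vanishes on
$\overline A$. Hence $\Phi_{-1}=0$ by \eqref{intersection}, and $L(1/2)=0$ by
\eqref{residue}.
\end{proof}

The map $i_*$ is defined over $\BQ$. We thus obtain a case of Deligne's conjecture on the
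Galois invariance of orders of vanishing \cite[2.7]{De}.

\begin{Cor}
Let $\tau_1$ and $\tau_2$ satisfy Hypothesis~\ref{hyptau}. Assume that their systems of
Hecke eigenvalues in $H^{d-1}(Y)$ are conjugate under an automorphism of $\BC$. Then their
$L$-functions either both vanish at $\half$, or both do not.
\end{Cor}

\section{The central derivative}\label{height}

Throughout this section, we assume that $L(1/2)=0$. By Theorem~\ref{value}, the cycles $Z$
and $Z_\varphi$ are homologically trivial.

\begin{Thm}[Central derivative]\label{derivative}
For one of the two cycles $Z'=\pm Z_\varphi$, we have
\[
h(Z,Z')=\pi^g\,\frac{L'(1/2)}{L(3/2)}\qquad\text{in }\BC/\CL .
\]
\end{Thm}

\begin{proof}
We have $\Phi_{-1}=0$. Let $\hat e=(e,\gamma)$ and $\hat e_\varphi$ be as in
Corollary~\ref{localterm}, and put
\[
\widehat Z:=\Bigl(Z,\ (i\times\mathrm{id})_*\gamma+\sum_j[E(\alpha_j)]\boxtimes\alpha_j^\vee\Bigr).
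\]
By Proposition~\ref{green}~(b), this is an arithmetic cycle with curvature zero. The
projection formula \cite[Prop.~2.3.1]{BGS} then gives
\begin{equation}\label{projection}
h(Z,Z_\varphi)=\adeg\bigl(\widehat Z|_{Y\times Y}\cdot\hat e_\varphi\bigr).
\end{equation}

The current $[E(\alpha_j)-\chi t\alpha_j]$ on $\oX$ has smooth $dd^c$. By
\cite[Thm.~1.2.2]{GS}, it equals a smooth form $\psi_j$, modulo the images of $\partial$
and $\bar\partial$. Hence
\[
\widehat Z=\iota(\hat e)+\Bigl(0,\sum_j\psi_j\boxtimes\alpha_j^\vee\Bigr).
\]
By Corollary~\ref{localterm}, the first summand does not contribute to
\eqref{projection}. We are left with
\[
h(Z,Z_\varphi)=\sum_j\int_{Y\times Y}(\psi_j\boxtimes\alpha_j^\vee)\wedge\varepsilon_\varphi .
\]

Let $\beta\in\overline A$. The form $\Theta_b(\beta)$ is $\partial$- and
$\bar\partial$-closed, so it has the same integral against $\psi_j$ as against
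$E(\alpha_j)-\chi t\alpha_j$. By \eqref{asymptotics}, the latter form is
$\approx\Phi_0\alpha_j$. Letting $b$ tend to infinity and applying \eqref{test} to both
sides, we find
\[
\int_Y\psi_j\wedge\beta=\int_Y\Phi_0\alpha_j\wedge\beta .
\]
It follows that
\[
h(Z,Z_\varphi)=\pm\sum_{j,k}\int_Y\Phi_0\alpha_j\wedge\alpha_k^\vee\cdot
\int_Y\varphi\alpha_k\wedge\alpha_j^\vee=\pm\tr(\varphi\,\Phi_0).
\]
Theorem~\ref{Phi}~(c) evaluates this trace as $\pi^gL'(1/2)/L(3/2)$.
\end{proof}

\begin{Cor}\label{nonzero}
Assume that $\pi^gL'(1/2)/L(3/2)$ is not a $\oQ$-linear combination of logarithms of
positive algebraic numbers. Then $Z$ is homologically trivial, and non-zero in
$CH^d(\oX\times Y)$. In particular, $e$ is not the residue of any element of
$CH^d(X\times Y,1)$.
\end{Cor}

\begin{proof}
If $Z=0$, then $h(Z,Z')=0$ in $\BC/\CL$.
\end{proof}

\begin{Rem}\label{missing}
The archimedean height of two cycle classes is defined only modulo $\CL$. Over a number
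field, the ambiguity is removed by adding the local heights at all other places. To
replace the hypothesis of Corollary~\ref{nonzero} by $L'(1/2)\ne0$, one would have to
compute these. We expect the finite places to contribute zero, once the self-intersection
along $Y$ is normalized by $[n]$ as in Corollary~\ref{localterm}. We have no proof of this
at the places of bad reduction.
\end{Rem}

\end{document}
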